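\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

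\begin{document}

\title{Optimal Exponents for Kloosterman Sums on Quasi-split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the best power saving for Kloosterman sums attached to the longest Weyl element of a quasi-split $p$-adic group, at any level. If the root system is irreducible with Coxeter number $h$, the best saving is $3/(2h)+O(h^{-2}\log h)$, and it exceeds $1/h$ outside the types $A_1$ and $A_2$. We compute it exactly for $G_2$ and $\GL_4$. In both cases it depends on the field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kloosterman sums make up the geometric side of the Kuznetsov formula, and one would like to know how much cancellation they have.

On $\GL_2$ there is square-root cancellation \cite{Sal32,Wei48}. The sums on $\GL_3$ were introduced by Bump, Friedberg and Goldfeld \cite{BFG88} and estimated by Stevens \cite{Ste87}. D\k{a}browski and Fisher \cite{DF97} sharpened these estimates by $p$-adic stationary phase. For split groups, the trivial bound is due to D\k{a}browski and Reeder \cite{DR98}. Power savings over it were found by Huang for $\GL_4$ \cite[Appendix]{GSW21}, by Man for $\mathrm{Sp}_4$ \cite{Man22}, and by Cai, Liu, Yang and Yang for $G_2$ \cite{CLYY26}. For $\GL_n$ they were found by Miao \cite{Mia24}, Blomer and Man \cite{BM24} and Linn \cite{Lin26}; the last two papers save an exponent of order $n^{-2}$. Recently Cai, Chai, Liu and Yang \cite[Theorem 1.1]{CCLY26} proved that the sums attached to the longest element have some power saving, for every split group and every level.

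In this paper we ask for the best saving. We determine it asymptotically for all quasi-split groups, and exactly for $G_2$ and $\GL_4$.

Let $G$ be a quasi-split reductive group over a $p$-adic field $F$. Let $B=AN$ be a Borel subgroup with modulus character $\delta$. The generic character $\psi_0$ of $N$ and the representative $\dot w_0$ of the longest Weyl element are fixed in Section \ref{sec-not}. Throughout, $K$ is a compact open subgroup of $G$ with $\psi_0|_{N\cap K}=1$. Put
\[
\Kl(t)=\sum_{[n_1\dot w_0tn_2]\in (N\cap K)\backslash (N\dot w_0tN\cap K)/(N\cap K)}\psi_0(n_1)\psi_0(n_2),\qquad t\in A.
\]
We say that $\Kl$ \emph{saves} $\sigma$ if
\[
|\Kl(t)|\ll \delta(t)^{-(1-\sigma)/2},\qquad t\in A\cap G^\der .
\]
As in \cite{CCLY26}, the implied constant may depend on $F$, $G$ and $K$. The trivial bound corresponds to $\sigma=0$, and square-root cancellation to $\sigma=1/2$. Let $\sigma(G,K)$ be the supremum of the savings. The theorem of \cite{CCLY26} states that $\sigma(G,K)>0$ for split $G$.

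\begin{thm}\label{thm-main}
Let $G$ be quasi-split, with irreducible absolute root system. Let $h$ be the Coxeter number, $L$ the number of positive roots and $H$ the sum of their heights. The following holds for every $K$.
\begin{enumerate}
\item With an absolute constant $C$,
\[
\frac{3}{2h}-C\,\frac{\log h}{h^2}\ \le\ \sigma(G,K)\ \le\ \frac{L}{2H}\ \le\ \frac{3}{2(h+1)}.
\]
\item We have $\sigma(G,K)\ge 1/h$, with equality exactly in the types $A_1$ and $A_2$.
\item In type $A_{n-1}$ with $n$ odd, $\sigma(G,K)\le \frac{3}{2(n+1)}-\frac{1}{2n(n+1)}$.
\end{enumerate}
\end{thm}

The lower bound is explicit (Theorem \ref{thm-upper} and Proposition \ref{prop-table}). For instance, $5/124\le\sigma(G,K)\le 3/62$ in type $E_8$. For an arbitrary quasi-split reductive group, let $h$ be the largest Coxeter number of a component of the absolute root system. Then the first inequality in (1) still holds, and $\sigma(G,K)\ge 3/(4h)$.

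One might hope for an exact formula for $\sigma(G,K)$ in terms of the root system. There is none, even for split groups.

\begin{thm}\label{thm-exact}
Let $G$ be split. For every $K$,
\[
\sigma(G,K)=\begin{cases}17/96&\text{if $G$ has type $G_2$ and $21$ is a square in $F$},\\
3/16&\text{if $G$ has type $G_2$ and $21$ is not a square in $F$},\\
11/40&\text{if $G$ has type $A_3$ and $-2$ is a square in $F$},\\
17/60&\text{if $G$ has type $A_3$ and $-2$ is not a square in $F$}.\end{cases}
\]
In each case the supremum is attained.
\end{thm}

Thus the best saving on $\GL_4(\BQ_p)$ is $11/40$ for $p\equiv1,3 \pmod 8$, and $17/60$ for all other $p$. We do not determine $\sigma(G,K)$ exactly in general, and we do not know whether the logarithm in Theorem \ref{thm-main} is needed. We make no claim of uniformity in $p$.

Here is an outline of the proofs. By a germ expansion, $\Kl(t)$ is a sum of oscillatory integrals over subsets of opposite Borel subgroups (Section \ref{sec-phase}). The critical points of the phase lie in the centralizer of a regular nilpotent element (Section \ref{sec-crit}). A contracting action splits each integral into shells and produces a large parameter on each shell. Near a critical point, stationary phase in the nondegenerate directions leaves an integral of the same kind on a smaller Levi subgroup. This gives an induction in which the only loss is the corank of the Hessians (Section \ref{sec-upper}). The total corank is $O(h\log h)$, whereas $L$ has order $h^2$. For the converse, a Fourier transform in $t$ isolates a single critical point (Section \ref{sec-lower}). Only $F$-rational critical points contribute, and this is why the field matters.

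Several ingredients come from earlier work. Germ expansions of Kloosterman integrals are due to Jacquet and Ye \cite{JY99} for $\GL_n$, and to Cai, Chai and Liu \cite{CCL26} for split groups. Our phase is the potential of Berenstein and Kazhdan \cite{BK07} and of Rietsch \cite{Rie08}, who identified its critical locus with an open part of the Peterson variety. The polynomials $P_i$ of Section \ref{sec-crit} are the $\tau$-functions of the nilpotent Toda lattice, studied by Casian and Kodama \cite{CK06}. Brumley and Templier \cite{BT14} used degenerate critical points to produce large values of real Whittaker functions.

\section{Notations and conventions}\label{sec-not}

Let $F$ be a finite extension of $\BQ_p$, with ring of integers $\CO$ and uniformizer $\varpi$. Let $\psi$ be a character of $F$ of conductor $\CO$. We write $\CS(X)$ for the locally constant functions of compact support on $X$.

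Roots are absolute roots, and $\Delta$ is the set of simple roots. Let $\ov B=A\ov N$ be the opposite Borel subgroup. Fix a Galois-stable pinning. Let $\chi:N\to F$ be the sum of the simple root coordinates, and put $\psi_0=\psi\circ\chi$. A dot denotes the Tits representative of a Weyl element. For split groups these are the choices of \cite{CCLY26}.

For $I\subset\Delta$, let $M_I$ be the standard Levi subgroup, $Z_I$ its center and $w_I$ its longest Weyl element. Let $N_I,\ov N_I,\ov B_I$ be the intersections of $N,\ov N,\ov B$ with $M_I$. Whenever $F$-points are taken, subsets of $\Delta$ are understood to be Galois-stable. Let $\delta_I$ be the modulus character of $AN_I$. Let $L_I$ be the number of positive roots of $M_I$, $H_I$ the sum of their heights, and $\lambda_I$ the sum of the positive coroots. For connected $I$, let $h_I$ be the Coxeter number. We often omit the index $I=\Delta$.

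For $J\subset I$, put $w_{I,J}=w_Iw_J$. Then $\dot w_I=\dot w_{I,J}\dot w_J$. The map $\Ad(\dot w_{I,J})$ sends $N_J$ into $N_I$ and preserves $\chi$ \cite[Proposition 9.3.5]{Spr98}. We have
\[
N_I=U_{I,J}\cdot \Ad(\dot w_{I,J})N_J,\qquad U_{I,J}=N_I\cap\Ad(\dot w_{I,J})\ov N_I,\qquad \dim U_{I,J}=L_I-L_J,
\]
and we normalize Haar measures compatibly.

A double coset $N_IgN_I\subset M_I$ is \emph{relevant} if $\chi(gng^{-1})=\chi(n)$ for all $n\in N_I\cap g^{-1}N_Ig$. The relevant double cosets are those of $\dot w_{I,J}a$ with $J\subset I$ and $a\in Z_J$. See \cite[Section 2.1]{CCL26}; the statement may be checked over a splitting field.

We use two facts on oscillatory integrals. The first follows from the Morse lemma with parameters and the evaluation of Gauss integrals; see \cite[Section 1]{Hei85}.

\begin{lem}[Stationary phase]\label{lem-sp}
Let $\Phi(u,s)$ be analytic near $0\in F^r\times F^n$. Suppose $\Phi(\cdot,0)$ has a nondegenerate critical point at $0$, and let $u^*(s)$ be the nearby critical point of $\Phi(\cdot,s)$. There is a neighborhood $V$ of $0$ such that, for $\varphi\in\CS(V)$ and $|\tau|$ large in terms of $\varphi$,
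\[
\int\varphi(u,s)\psi(\tau\Phi(u,s))\,du=\gamma(\tau)|\tau|^{-r/2}\varphi(u^*(s),s)\,\psi\big(\tau\Phi(u^*(s),s)\big).
\]
Here $|\gamma(\tau)|$ is a positive constant.
\end{lem}

\begin{lem}[van der Corput; see \cite{Clu11}]\label{lem-vdc}
Let $f$ be a power series converging on $\CO$, with $|f^{(d)}|\ge c>0$ on $\CO$ for some $d\ge1$. Then $\int_\CO\psi(\tau f(v))dv\ll|\tau|^{-1/d}$. The constant depends only on $F$, $d$, $c$ and a bound for the coefficients of $f-f(0)$.
\end{lem}
\begin{proof}
Divide $\CO$ into boundedly many discs, on each of which $f'$ is a unit times a polynomial of degree less than $d$. Let $R=C|\tau|^{-1/d}$ with $C$ large; we may assume $R$ is small. The points within $R$ of a zero of $f'$ have measure $O(R)$. The rest is a union of discs of radius $\asymp R$. The function $f$ maps each of them bijectively, with $|f'|$ constant, onto a disc of radius $\gg R^d$. These discs contribute zero.
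\end{proof}

\section{The phase function}\label{sec-phase}

For $t\in A$, put $X_I(t)=\ov B_I\cap N_I\dot w_ItN_I$. This is a closed subset of $\ov B_I$. The map $x=n_1\dot w_Itn_2\mapsto n_1$ identifies it with an open subset of $N_I$. Define
\[
W_I(x)=\chi(n_1)+\chi(n_2),\qquad d_tx=\delta_I(t)^{1/2}dn_1 .
\]

For $\eps\in F$, let $x\mapsto\eps\cdot x$ be the endomorphism of $\ov B_I$ which fixes $A$ and multiplies the root spaces of height $-j$ by $\eps^j$. It is polynomial in $\eps$, and $0\cdot x$ is the $A$-component of $x$. Let $\CN_I\subset\ov N_I$ be the exponential of a fixed lattice graded by height. Note that
\begin{equation}\label{eq-delta}
\delta_J(\lambda_I(\eps))^{1/2}=|\eps|^{H_J},\qquad J\subset I.
\end{equation}

\begin{lem}[Scaling]\label{lem-scale}
Let $\eps=\varpi^{2k}$. Then $x\mapsto\eps\cdot x$ is a measure preserving bijection $X_I(t)\to X_I(t\lambda_I(\eps))$, and $W_I(\eps\cdot x)=\eps^{-1}W_I(x)$.
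\end{lem}
\begin{proof}
The map is conjugation by $a=\lambda_I(\varpi^{-k})$, and $a\dot w_Ita^{-1}=\dot w_Ita^{-2}$. This conjugation multiplies $\chi$ by $\eps^{-1}$ and $dn_1$ by $|\eps|^{-H_I}$. Now use \eqref{eq-delta}.
\end{proof}

Let $J\subset I$. The map $(u,x',n)\mapsto u\dot w_{I,J}x'n$ is an open immersion $U_{I,J}\times\ov B_J\times N_I\to M_I$. On the part of $\ov B_I$ lying in its image, we use $(u,x')$ as coordinates. We call this the \emph{$J$-chart}. For $x=u\dot w_{I,J}x'n$ in the chart, put
\[
\Psi(u,x')=\chi(u)+\chi(n).
\]
This function is analytic on the whole chart.

\begin{lem}[Descent]\label{lem-descent}
A point $x=(u,x')$ of the $J$-chart lies in $X_I(t)$ if and only if $x'\in X_J(t)$. In that case $(\delta_I/\delta_J)(t)=(\delta_I/\delta_J)(0\cdot x')$, and
\[
W_I(x)=W_J(x')+\Psi(u,x'),\qquad d_tx=(\delta_I/\delta_J)^{1/2}(0\cdot x')\,du\,d_tx'.
\]
\end{lem}
\begin{proof}
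Write $x'=m_1\dot wam_2$ by the Bruhat decomposition of $M_J$. Then
\[
x=u\,\Ad(\dot w_{I,J})(m_1)\cdot\dot w_{I,J}\dot wa\cdot m_2n .
\]
The assertions follow from Section \ref{sec-not} and the fact that $\delta_I/\delta_J$ extends to a positive character of $M_J$.
\end{proof}

For $f\in\CS(G)$, put
\[
O(t,f)=\int_{N\times N}f(n_1\dot w_0tn_2)\psi_0(n_1n_2)\,dn_1dn_2 .
\]
Then $\Kl(t)$ is a positive constant times $O(t,1_K)$. For $\omega\in\CS(A)$ and $k\ge0$, put
\[
\CG_J(t;\omega,k)=\int_{X_J(t)}1_{\varpi^{2k}\cdot\CN_J}(\ov n)\,\omega(a)\,\psi(W_J(x))\,d_tx,\qquad x=\ov na.
\]
As in Lemma \ref{lem-descent}, $\CG_J(t;\omega,k)\neq0$ implies $\delta(t)\asymp\delta_J(t)$. We need the germ expansion in the following form.

\begin{lem}\label{lem-germ}
For $f\in\CS(G)$ there are $\omega_J\in\CS(A)$ and integers $k_J$ with
\[
\delta(t)^{1/2}O(t,f)=\sum_{J\subset\Delta}\CG_J(t;\omega_J,k_J),\qquad \omega_\Delta(1)=\int_Nf(n)\psi_0(n)\,dn.
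\]
Each $k_J$ may be taken as large as we please in terms of $\omega_J$.
\end{lem}
\begin{proof}
For $\varphi\in\CS(\ov B_J)$, define $f_\varphi(u\dot w_{\Delta,J}x'n)=f_1(u)\varphi(x')f_2(n)$, where $f_1,f_2$ are test functions with $\int f_i\psi_0=1$. The computation in Lemma \ref{lem-descent} gives
\[
\delta_J(t)^{1/2}O(t,f_\varphi)=\int_{X_J(t)}\varphi\,\psi(W_J)\,d_tx'.
\]
The support of $f_\varphi$ meets only the Bruhat cell of $w_{\Delta,J}$ and cells of greater length.

Number the cells by increasing length, and let $G_j$ be the open union of the cells with number at least $j$. The integral $O(t,f)$ depends only on the class of $f$ in the $\psi_0$-twisted $N\times N$-coinvariants. Suppose $f\in\CS(G_j)$, and let $BwB$ be the $j$-th cell. The coinvariants of $\CS(BwB)$ are the test functions on the set of relevant double cosets in $BwB$. Thus they vanish unless $w=w_{\Delta,J}$ for some $J$. In that case they are identified with $\CS(Z_J)$ by $a\mapsto\int f(u\dot w_{\Delta,J}an)\psi_0(un)\,du\,dn$.

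Extend this function to $\omega\in\CS(A)$, choose any $k$, and put $\varphi(\ov na)=1_{\varpi^{2k}\cdot\CN_J}(\ov n)\omega(a)$. Then $f-f_\varphi$ has the same class as an element of $\CS(G_{j+1})$. If $w$ is not of the form $w_{\Delta,J}$, this holds for $f$ itself. Induction on $j$ proves the lemma, with $\omega_J=(\delta/\delta_J)^{1/2}\omega$.
\end{proof}

\section{The critical points}\label{sec-crit}

Fix a nondegenerate invariant form on the Lie algebra of $G$. On $N_I$ we have $\chi(n)=\langle e_I,\log n\rangle$, where $e_I$ is a sum of negative simple root vectors. Let $\CC_I\subset\ov B_I$ be the centralizer of $e_I$ in $M_I$. By Kostant \cite{Kos59}, $\CC_I=Z_I\times Y_I$, where $Y_I=\exp\fy_I\subset \ov N_I$ is commutative. The space $\fy_I$ is graded by height, and its weights under the scaling are the exponents of $M_I$.

For $x\in\ov B_I$ and $n\in N_I$ near $1$, write $nx=(n\star x)n'$ with $n\star x\in\ov B_I$ and $n'\in N_I$. Put $\phi(n,x)=\chi(n)-\chi(n')$. The local action $\star$ preserves $X_I(t)$ and $d_tx$, and
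\begin{equation}\label{eq-deriv}
W_I(n\star x)=W_I(x)+\phi(n,x),\qquad
\frac{d}{d\nu}\Big|_{\nu=0}\phi(\exp\nu X,x)=\langle e_I-\Ad(x)e_I,X\rangle\quad (X\in\fn_I).
\end{equation}
Indeed, the derivative of $n'$ is the $\fn_I$-component of $\Ad(x^{-1})X$, and $e_I\perp\ov\fb_I$. The linear form in \eqref{eq-deriv} is zero exactly when $x\in\CC_I$.

Let $y\in\CC_I\setminus Z_I$. Its double coset is relevant, because $y$ fixes $e_I$. So there is a unique $J=J(y)\subsetneq I$ such that $y=(u_0,a)$ in the $J$-chart, with $a\in Z_J$. By relevance, the first identity in \eqref{eq-deriv} also holds for $\Psi(\cdot,a)$ on $\ov B_I\cap N_IyN_I$. Therefore
\begin{equation}\label{eq-crit}
\text{the critical scheme of }\Psi(\cdot,a)\text{ is }\CC_I\cap N_IyN_I .
\end{equation}

\begin{defn}
Let $r(y)$ and $c(y)$ be the rank and the corank of the Hessian of $\Psi(\cdot,a)$ at $u_0$, so that $r(y)+c(y)=L_I-L_J$. Choose coordinates $(u',v)$ centered at $u_0$ in which
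\begin{equation}\label{eq-split}
\Psi(u,a)=\Psi(u_0,a)+Q(u')+g(v),
\end{equation}
with $Q$ a nondegenerate quadratic form in $r(y)$ variables. Let $d(y)\ge3$ be the order of vanishing of $g$, with $d(y)=\infty$ if $c(y)=0$. Let $\mu(y)$ be the length of the critical scheme at $u_0$.
\end{defn}

If $c(y)>0$, then $\mu(y)\ge(d(y)-1)^{c(y)}$, with equality when $c(y)=1$. These invariants are unchanged by central translations, central isogenies and field extensions. To compute them we may work over $\ov F$, with $M_I$ semisimple and simply connected and $y\in Y_I$. The corank is additive over the components of $I$.

In this setting, let $P_i$ be the regular function on $M_I$ whose value at $n_1\dot w_Itn_2$ is the $i$-th fundamental character of $t$. It is the extreme matrix coefficient of a fundamental representation. We have $P_i(y)=0$ if and only if $\alpha_i\in J(y)$. Write $\lambda_I=\sum l_i\alpha_i^\vee$, and let $m_i$ be the exponents.

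\begin{lem}\label{lem-finite}
The map $P=(P_i):Y_I\to\mathbb A^{|I|}$ is finite and flat of degree $\prod_i l_i/m_i$. Every $J\subsetneq I$ occurs as $J(y)$ over $\ov F$. Near $y$, the critical scheme is a closed subscheme of the fibre of $P$, and equals the fibre if $J(y)=\emptyset$. In particular $\mu(y)\le\deg P$.
\end{lem}
\begin{proof}
The function $P_i$ has weight $l_i$ under the scaling, and the only common zero of the $P_i$ on $Y_I$ is $1$. Hence they form a homogeneous system of parameters. The $P_i$ are constant on double cosets, and they define the double cosets of the open cell. Now use \eqref{eq-crit}.
\end{proof}

In type $A_{n-1}$ we identify $e_I$ with multiplication by $z$ on $\ov F[z]/(z^n)$. Then $y=\sum_k \mathsf h_kz^k$ with $\mathsf h_0=1$. Up to nonzero constants,
\begin{equation}\label{eq-toeplitz}
P_j(y)=\det(\mathsf h_{n-j+k-l})_{1\le k,l\le j}.
\end{equation}

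\begin{lem}\label{lem-corank}
Let $I$ be connected, $y\in\CC_I\setminus Z_I$ and $J=J(y)$.
\begin{enumerate}
\item We have $c(y)\le|I|-1$. If $J\ne\emptyset$, then $c(y)\le|I|-2$.
\item In type $A_{n-1}$, let $k$ be the size of the largest block of $M_J$. Then $c(y)\le n-1-k$. If there are only two blocks, then $c(y)=0$. If $J=\emptyset$, then $c(y)\le(n-1)/2$.
\item In the types $B_n,C_n,D_n$, let $n'\geq 0$ be the rank of the orthogonal or symplectic factor of $M_J$. Then $c(y)\le n-1-n'$ in the types $B_n,C_n$, and $c(y)\le n-n'$ in type $D_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\fb$ be the Lie algebra of $AN_I$. Let $\ov\fu$ be the sum of the negative root spaces of $M_I$ outside $M_J$. The tangent space at $y$ to the intersection of $Y_I$ with the Bruhat cell of $y$ is
\[
\fk=\fy_I\cap(\fb+\Ad(y^{-1})\fb)=\fy_I\cap\Ad(n_0)(\fb+\ov\fu)
\]
for some $n_0\in N_I$. The map $\Ad(n_0)$ does not change the component of lowest height of a vector. So this component lies in $\fy_I\cap\ov\fu$ for every vector of $\fk$. Hence $\dim\fk\le\dim(\fy_I\cap\ov\fu)$.

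The curve $\eps\cdot y$ stays in $Y_I$ and in the cell of $y$. Along it, $a$ is multiplied by $(\lambda_I-\lambda_J)(\eps)$. Its tangent vector therefore lies in $\fk$ and is not tangent to $N_IyN_I$. By \eqref{eq-crit},
\begin{equation}\label{eq-corank}
c(y)\le\dim\fk-1\le |I|-1-\operatorname{rank}\big(\fy_I\to\operatorname{Lie}M_J\big).
\end{equation}
This projection sends $e_I$ to $e_J$, which gives (1). In the standard representation of a classical group, it sends $e_I^j$ to $e_J^j$. The space $\fy_I$ contains all positive powers of $e_I$ in type $A$, and all odd powers in the other classical types. So the rank is at least $k-1$ in type $A$, at least $n'$ in the types $B,C$, and at least $n'-1$ in type $D$. This gives (3) and the first claim of (2).

Suppose there are two blocks, of sizes $n_1,n_2$. On the cell, the polynomials $y$ and $y'=y^{-1}\bmod z^n$ have degrees $n_2$ and $n_1$. Thus $yy'=1+\xi z^n$ with $\xi\ne0$, so $y$ and $y'$ are coprime. A first order deformation of this factorization with constant terms $1$ is then determined by the deformation of $\xi$. Hence $\dim\fk\le1$ and $c(y)=0$.

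Finally let $J=\emptyset$. For $j\le n/2$, the determinant \eqref{eq-toeplitz} involves only the $\mathsf h_k$ with $k\ge n-2j+1$. Its derivative in $\mathsf h_{n-2j+1}$ is $\pm P_{j-1}(y)\ne0$, where $P_0=1$. So $dP$ has rank at least $\lfloor n/2\rfloor$, and Lemma \ref{lem-finite} gives the last claim.
\end{proof}

Call $y$ \emph{degenerate} if $c(y)>0$. In small rank we can list the degenerate points. Statements on rationality in the next lemma refer to split groups.

\begin{lem}\label{lem-small}
Let $y\in Y_I\setminus\{1\}$.
\begin{enumerate}
\item In the types $A_2,B_2,G_2$, every degenerate $y$ has $J(y)=\emptyset$, $c(y)=1$ and $d(y)=3$. Such points exist over $\ov F$. In type $G_2$, they exist over $F$ if and only if $21$ is a square in $F$.
\item In type $A_3$, every degenerate $y$ has $c(y)=1$ and $d(y)\le4$. There is an $F$-point with $J(y)=\emptyset$ and $d(y)=3$. There is one with $J(y)=\emptyset$ and $d(y)=4$ if and only if $-2$ is a square in $F$. If $J(y)\neq\emptyset$ and $d(y)=4$, then $y=\exp(y_3z^3)$ and $J(y)=\{\alpha_2\}$.
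\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{lem-corank} we may assume $J(y)=\emptyset$. In the representations of dimension $n=3,4,7$, the element $e_I=z$ is a single Jordan block. So $y=\exp(y_1z+y_mz^m)$ with $m=2,3,5$, and $P_1,P_2$ are given by \eqref{eq-toeplitz}. Eliminating $y_m$ by means of $P_1$, we find respectively
\[
P_2=y_1^2-P_1,\qquad P_2=\frac{y_1^4}{4}-P_1y_1,\qquad P_2=\frac{P_1^2}{y_1^2}-\frac{P_1y_1^4}{36}+\frac{y_1^{10}}{144^2}.
\]
In the last case $y_1\ne0$, since $P_1=y_1y_5+y_1^6/720$. The degenerate points are the zeros of $\partial P_2/\partial y_1$ at fixed $P_1\neq0$. In the first two cases these zeros are simple, and $P_2\ne0$ there. For $G_2$, put $x=y_1^6/(144P_1)$. Then
\[
P_2=\frac{P_1^2}{y_1^2}(x^2-4x+1),\qquad \frac{\partial P_2}{\partial y_1}=\frac{2P_1^2}{y_1^3}(5x^2-8x-1).
\]
The zeros $x=(4\pm\sqrt{21})/5$ are simple, and $P_2\ne0$ there.

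(2) Write $y=\exp(y_1z+y_2z^2+y_3z^3)$. By \eqref{eq-toeplitz}, $P_1=S+D$ and $P_3=S-D$, where
\begin{equation}\label{eq-A3}
S=\frac{y_1^3}{6}+y_3,\qquad D=y_1y_2,\qquad\text{and}\qquad P_2=\frac{y_1^4}{4}+y_2^2-Sy_1 .
\end{equation}
If $y_1\ne0$, the fibre of $P$ is locally the zero scheme of $x^6/4-Sx^3-P_2x^2+D^2$ at $x=y_1$. This polynomial has at most four terms, so the multiplicity is at most $3$. It equals $3$ exactly when $S=2y_1^3$ and $y_2^2=-y_1^4/2$, and then $P_1P_2P_3\ne0$. At $y_1=S=1$, $y_2=0$ it equals $2$, and again $P_1P_2P_3\ne0$. If $y_1=0\ne y_2$, the fibre is reduced at $y$. If $y_1=y_2=0$, its local ring is $\ov F[y_2]/(y_2^3)$. Now apply Lemma \ref{lem-finite}.
\end{proof}

\begin{defn}[The total corank]
Put $b(\emptyset)=\beta(\emptyset)=0$ and, with $J=J(y)$,
\[
b(I)=\max_{y\in(\CC_I\setminus Z_I)(\ov F)}\big(c(y)+b(J)\big),\qquad
\beta(I)=\max_{y\in(\CC_I\setminus Z_I)(F)}\Big(c(y)+\min\Big\{\beta(J),\,b(J)-\frac{2}{d(y)}\Big\}\Big).
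\]
For $I\ne\emptyset$, put $\sigma_I=(L_I-b(I))/(2H_I)$.
\end{defn}

The function $b$ is additive over components. By Lemma \ref{lem-finite}, it is monotone in $I$, and $d(y)$ is bounded on degenerate points. By induction,
\begin{equation}\label{eq-strict}
\beta(I)\le b(I),\qquad\text{and}\qquad \beta(I)<b(I)\ \text{ if }b(I)>0.
\end{equation}
For connected $I$, put $b^*(I)=L_I-2H_I/h_I$. Then $\sigma_I\ge1/h_I$ if and only if $b(I)\le b^*(I)$.

\begin{prop}\label{prop-table}
Let $a_n$ be the value of $b$ in type $A_{n-1}$. Then $a_3=1$, $a_n\le n\log n$ for all $n$, and $a_n\le(n-1)(n-2)/6$ for $n\ne3$. The other types are bounded as follows.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&h&L&H&b^*&b\le\\ \hline
A_{n-1}&n&n(n-1)/2&(n^3-n)/6&(n-1)(n-2)/6&a_n\\
B_2&4&4&7&1/2&1\\
B_n,C_n\ (n\ge3)&2n&n^2&n(n+1)(4n-1)/6&(n-1)(2n-1)/6&n-2+a_n\\
D_n\ (n\ge4)&2n-2&n(n-1)&n(n-1)(2n-1)/3&n(n-2)/3&n-2+a_n\\
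G_2&6&6&16&2/3&1\\
F_4&12&24&110&17/3&4\\
E_6&12&36&156&10&9\\
E_7&18&63&399&56/3&14\\
E_8&30&120&1240&112/3&20
\end{array}
\]
Consequently $b\le b^*$ outside the types $A_2,B_2,G_2,B_3,C_3,D_4$. In these six types, $\sigma_I$ is at least $\frac14,\frac3{14},\frac5{32},\frac7{44},\frac7{44},\frac9{56}$ respectively.
\end{prop}
\begin{proof}
We use Lemma \ref{lem-corank} and induction on the rank.

In type $A_{n-1}$, let $n_i$ be the block sizes of $M_J$, and $k$ the largest. Then
\[
c(y)+\sum a_{n_i}\le n-k+n\log k\le n\log n .
\]
We have $a_1=a_2=0$, and $a_3=1$ by Lemma \ref{lem-small}. Put $a_n^*=(n-1)(n-2)/6$ and let $n\ge4$. We check that $c(y)+\sum a_{n_i}\le a_n^*$.
\begin{itemize}
\item If $k\le2$, the left side is at most $n-3\le a_n^*$.
\item If $k\in\{3,4\}$, it is at most $n-4+\lfloor n/3\rfloor$. This is at most $a_n^*$ unless $n=6$. For $n=6$ the left side is at most $3$, because $c(y)=0$ for the blocks $(3,3)$.
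\item If $k\ge5$, then $\sum a_{n_i}\le na_k^*/k$, and $a_n^*-na_k^*/k=(n-k)(n-2/k)/6\ge n-1-k$.
\end{itemize}

Consider the other classical types. Additivity and monotonicity give $a_k+a_l\le a_{k+l}$. If $J=\emptyset$, then $c(y)\le n-1\le n-2+a_n$. If $J\ne\emptyset$ lies in a subdiagram corresponding to $\GL_n$, then $c(y)+b(J)\le n-2+a_n$. Otherwise $n'\ge1$ in the types $B,C$, and the factor of rank $n'$ has $b\le n'-1+a_{n'}$. In type $D$ we have instead $n'\ge2$ and $b\le n'-2+a_{n'}$. In both cases
\[
c(y)+b(J)\le n-2+a_{n'}+a_{n-n'}\le n-2+a_n.
\]

The rank two entries follow from Lemma \ref{lem-corank}(1). The proper subdiagrams of $F_4,E_6,E_7,E_8$ successively have $b\le2,5,9,14$, and the same lemma gives the last four entries. The final assertions follow from the table.
\end{proof}

\section{The upper bound for Kloosterman sums}\label{sec-upper}

In this section $G$ is any quasi-split reductive group, and $\sigma\ge0$ is fixed. The induction requires perturbations of $W_I$. It also carries one auxiliary variable $\zeta$, to which Lemma \ref{lem-vdc} is applied at the last step.

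\begin{defn}
Let $2\le d\le\infty$. A \emph{$d$-phase} on $I$ is an analytic function $\Phi(x,s,\zeta)$ near a point $(a,0,0)\in\ov B_I\times F^n\times F$, where $a\in A$ and $n\geq0$. If $d<\infty$, we require
\[
\partial_\zeta\Phi=\eta(s)\Theta(x,s,\zeta),\qquad \partial_\zeta^{d-1}\Theta(a,0,0)\ne0,
\]
with $\eta$ and $\Theta$ analytic. For real $\kappa$, the pair $(I,\kappa)$ is \emph{$d$-good} if for every $d$-phase there is a neighborhood $V$ of $(a,0,0)$ such that, for each $\varphi\in\CS(V)$,
\begin{equation}\label{eq-good}
\int_F\int_{X_I(t)}\varphi(x,s,\zeta)\,\psi\big(\tau(W_I(x)+\Phi(x,s,\zeta))\big)\,d_tx\,d\zeta
\ll|\tau|^{-\kappa}\,|\tau\eta(s)|^{-1/d}\,\delta_I(t)^{\sigma/2}
\end{equation}
uniformly in $t\in A$, in $s$, and in all $\tau$ with $|\tau|$ large in terms of $\Phi$ and $\varphi$. The middle factor is omitted if $d=\infty$.
\end{defn}

A pair remains $d$-good when $\kappa$ is decreased.

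\begin{prop}\label{prop-ind}
The pair $(\emptyset,0)$ is $d$-good for all $d$. Let $I\ne\emptyset$ and $\kappa\ge\sigma H_I$. Suppose that each $F$-point $y$ of $\CC_I\setminus Z_I$ satisfies one of the following:
\begin{itemize}
\item[(a)] $(J(y),\kappa-r(y)/2)$ is $d$-good;
\item[(b)] $d=\infty$, and $(J(y),\kappa-r(y)/2-1/d(y))$ is $d(y)$-good.
\end{itemize}
Then $(I,\kappa)$ is $d$-good.
\end{prop}
\begin{proof}
We have $X_\emptyset(t)=\{t\}$. So the first assertion is trivial for $d=\infty$. For finite $d$ it is Lemma \ref{lem-vdc}, applied to an antiderivative of $\Theta$.

\emph{Shells.} Let $\Phi$ be a $d$-phase on $I\ne\emptyset$. Choose a compact open neighborhood $\Omega\subset A$ of $a$ such that $\Phi$ is a $d$-phase at every point of $\Omega\times\{(0,0)\}$. Put
\[
\Sigma=(\CN_I\setminus\varpi^2\cdot\CN_I)\,\Omega .
\]
This set is compact, open and disjoint from $A$. The sets $\eps\cdot\Sigma$, for $\eps=\varpi^{2k}$ and $k\ge k_0$, partition the complement of $\Omega$ in $(\varpi^{2k_0}\cdot\CN_I)\Omega$. Also $X_I(t)$ does not meet $A$. Put
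\[
\tau'=\tau/\eps,\qquad t'=t\lambda_I(\eps)^{-1}.
\]
By Lemma \ref{lem-scale}, for small $V$ the left side of \eqref{eq-good} equals
\begin{equation}\label{eq-shell}
\sum_{\eps}\int_F\int_{X_I(t')\cap\Sigma}\varphi(\eps\cdot x,s,\zeta)\,\psi\big(\tau'(W_I(x)+\eps\Phi(\eps\cdot x,s,\zeta))\big)\,d_{t'}x\,d\zeta .
\end{equation}
We regard $\eps$ as a new parameter near $0\in F$. The amplitude is locally constant in $(x,\eps,s,\zeta)$, and the perturbation $\eps\Phi(\eps\cdot x,s,\zeta)$ is analytic.

For each $y\in\Sigma$ we shall find a neighborhood $V_y$ of $(y,0,0,0)$ with the following property: \eqref{eq-shell} satisfies the required bound when its amplitude is replaced by any $\varphi'\in\CS(V_y)$. Finitely many $V_y$ cover the product of $\Sigma$ with a neighborhood of $0$. This fixes $k_0$ and $V$ independently of $\varphi$, and a partition of unity finishes the proof.

\emph{Case 1: $y\notin\CC_I$.} Choose $X\in\fn_I$ with $\langle e_I-\Ad(y)e_I,X\rangle\ne0$. Replace $x$ by $\exp(\nu X)\star x$. For $\nu$ in a small disc, this preserves $\varphi'$ and the measure. By \eqref{eq-deriv}, it changes the phase by $\tau'$ times an analytic function of $(\nu,x,\eps,s,\zeta)$. This function is independent of $t'$, and its $\nu$-derivative is bounded away from $0$ if $V_y$ is small. Averaging over $\nu$ shows that each term of \eqref{eq-shell} vanishes when $|\tau'|$ is large.

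\emph{Case 2: $y\in\CC_I$.} Let $J=J(y)$, and write $y=(u_0,a')$ in the $J$-chart. By Lemma \ref{lem-descent}, the phase is $\tau'(W_J(x')+\Phi_1)$, where
\[
\Phi_1=\Psi(u,x')+\eps\Phi(\eps\cdot x(u,x'),s,\zeta).
\]
Take coordinates $u=(u',v)$ as in \eqref{eq-split}. All Jacobian factors are locally constant, and we absorb them in the amplitude. Apply Lemma \ref{lem-sp} in $u'$, with parameters $(x',v,\eps,s,\zeta)$. This gives a factor $\gamma(\tau')|\tau'|^{-r(y)/2}$ and a new test function independent of $\tau'$. The new phase is $\tau'(W_J+\Phi_2)$, where $\Phi_2=\Phi_1|_{u'=u^*}$.

Assume (a). We claim that $\Phi_2$ is a $d$-phase on $J$ at $a'$, with parameters $(s,\eps,v)$. Let $d<\infty$. Since $u^*$ is a critical point,
\[
\partial_\zeta\Phi_2=\eps\eta(s)\Theta_2,\qquad \Theta_2=\Theta(\eps\cdot x(u^*,v,x'),s,\zeta).
\]
At $\eps=0$ the point $u^*$ does not depend on $\zeta$. So at the base point, $\partial_\zeta^{d-1}\Theta_2=\partial_\zeta^{d-1}\Theta(0\cdot y,0,0)\ne0$. This proves the claim. Now apply (a) and integrate trivially over $v$. Since $\tau'\eps=\tau$, each term of \eqref{eq-shell} is
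\begin{equation}\label{eq-term}
\ll|\tau'|^{-\kappa}\,|\tau\eta(s)|^{-1/d}\,\delta_J(t')^{\sigma/2}.
\end{equation}

Assume (b). We may suppose $c(y)>0$, since otherwise (a) holds. After a linear change of $v$, we have $\partial_{v_1}^{d(y)}g(0)\ne0$. At $x'=a'$ and $\eps=0$, the function $\Phi_2$ is a constant plus $g(v)$. So $\Phi_2$ is a $d(y)$-phase with auxiliary variable $v_1$ and with $\eta=1$. We integrate trivially over $\zeta$ and the other $v_i$, and obtain \eqref{eq-term} again.

It remains to sum over $\eps$. If $V_y$ is small, Lemma \ref{lem-descent} shows that a term vanishes unless
\begin{equation}\label{eq-oneshell}
(\delta_I/\delta_J)(t')=(\delta_I/\delta_J)(a').
\end{equation}
By \eqref{eq-delta} and $H_J<H_I$, this leaves at most one $\eps$ for each $t$. It also gives $\delta_J(t')\asymp\delta_I(t')=|\eps|^{-2H_I}\delta_I(t)$. Thus \eqref{eq-term} is $O(|\eps|^{\kappa-\sigma H_I})$ times the right side of \eqref{eq-good}, and $\kappa\ge\sigma H_I$.
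\end{proof}

\begin{lem}\label{lem-top}
Suppose that for each $J\subset\Delta$, some pair $(J,\kappa)$ is $\infty$-good. Then $\Kl$ saves $\sigma$. The estimate \eqref{eq-good} is needed only for $\Phi=0$.
\end{lem}
\begin{proof}
Let $\omega\in\CS(A)$. By compactness, there is $k_1$ such that \eqref{eq-good} holds for $\Phi=0$ and the amplitude $1_{\varpi^{2k_1}\cdot\CN_J}(\ov n)\omega(a)$. Take $\tau=\varpi^{-2k_2}$ with $k_2$ large and fixed. Lemma \ref{lem-scale} gives $\CG_J(t;\omega,k_1+k_2)\ll\delta_J(t)^{\sigma/2}$. On the support, $\delta_J(t)\asymp\delta(t)$. Now apply Lemma \ref{lem-germ}.
\end{proof}

\begin{thm}\label{thm-upper}
For every quasi-split reductive $G$ with $\Delta\neq\emptyset$ and every $K$, the sum $\Kl$ saves
\[
\sigma=\min\Big\{\frac{L-\beta(\Delta)}{2H},\ \min_{I\subsetneq\Delta\text{ connected}}\sigma_I\Big\}.
\]
In particular, it saves the minimum of $\sigma_I$ over all connected $I\subset\Delta$.
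\end{thm}
\begin{proof}
Since $L_I$, $H_I$ and $b(I)$ are additive over components, $(L_I-b(I))/2\ge\sigma H_I$ for all $I\ne\Delta$. Recall that $r(y)=L_I-L_J-c(y)$. By Proposition \ref{prop-ind}(a) and induction, $(I,(L_I-b(I))/2)$ is $d$-good for all $d$ and all $I\ne\Delta$.

A second induction shows that $(I,(L_I-\beta(I))/2)$ is $\infty$-good for all $I\subset\Delta$. Here we use (a) or (b), according to which term attains the minimum in the definition of $\beta$. Lemma \ref{lem-top} completes the proof.
\end{proof}

\section{The lower bound for Kloosterman sums}\label{sec-lower}

\begin{thm}\label{thm-lower}
Let $y\in Y(F)$ with $J(y)=\emptyset$. Then for every $K$,
\[
\sigma(G,K)\le\frac1H\Big(\frac{L-c(y)}{2}+\frac{c(y)}{d(y)}\Big).
\]
\end{thm}
\begin{proof}
Replacing $G$ by $G^\der$, we may assume $G$ is semisimple. Let $y\in X(t_0)$. We consider $t=t'\lambda(\eps)$, with $t'$ near $t_0$ and $\eps=\varpi^{2k}\to0$. Put $\tau=1/\eps$, so that $\delta(t)^{1/2}\asymp|\tau|^{-H}$.

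\emph{Step 1: reduction to a fixed amplitude.} Apply Lemma \ref{lem-germ} to $1_K$, with $k_\Delta$ large. Then $\omega_\Delta(1)\ne0$. The terms with $J\ne\Delta$ vanish for small $\eps$, because $(\delta/\delta_J)(t)\to0$. Split $\CG_\Delta$ into shells $\eps'\cdot\Sigma$, as in the proof of Proposition \ref{prop-ind}. By Case 1 and \eqref{eq-oneshell}, a shell contributes only if $\eps'/\eps$ lies in a fixed finite set. Enlarge this set so that the shell of $\eps\cdot y$ is included. Lemma \ref{lem-scale} gives
\begin{equation}\label{eq-fixed}
\delta(t)^{1/2}O(t,1_K)=\int_{X(t')}\varphi(x)\psi(\tau W(x))\,d_{t'}x,
\end{equation}
where $\varphi\in\CS(\ov B)$ is independent of $\eps$ and $t'$, and $\varphi(y)\ne0$.

\emph{Step 2: a Fourier transform in $t'$.} For $x=n_1\dot w_0t_0n_2\in X(t_0)$, let $\theta(x)$ be the image of $n_1$ in the vector space $N/[N,N]$. For $a\in A$ near $1$, the map $x\mapsto ax$ sends $X(t_0)$ to $X(t_0w_0(a))$. It preserves $\varphi$ and the measure, and
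\[
W(ax)=W(x)+\xi_a(\theta(x)),\qquad \xi_a=\chi\circ\Ad(a)-\chi .
\]
The linear forms $\xi_a$ fill a neighborhood of $0$. Average \eqref{eq-fixed} against $\psi(-\tau\xi_a(\theta(y)))$, with $\xi_a$ running over a small lattice. Whenever $|\tau|R$ is large, we find a $t'$ at which \eqref{eq-fixed} is at least as large in absolute value as
\begin{equation}\label{eq-cut}
\int_{x\in X(t_0),\ \|\theta(x)-\theta(y)\|\le R}\varphi(x)\psi(\tau W(x))\,d_{t_0}x .
\end{equation}

\emph{Step 3: $\theta$ separates the critical points.} Suppose $x=n_1\dot w_0t_0n_2$ centralizes $e$. Then
\[
\Ad(n_1^{-1})e=\Ad(\dot w_0t_0n_2)e\in(e+\fb)\cap(\Ad(\dot w_0t_0)e+\ov\fb).
\]
An element of this intersection is determined by its component in $\operatorname{Lie}A$. That component is a linear function of $\theta(x)$. By Kostant's theorem \cite[Theorem 1.2]{Kos78}, $e+\fb$ is the product of $N$ with a slice through $e$, so $n\mapsto\Ad(n)e$ is a closed immersion. Hence $\theta(x)$ determines $x$. The argument applies to points with values in any $F$-algebra. So $y$ is the only critical point with $\theta(x)=\theta(y)$, and $d\theta$ is injective on the kernel of the Hessian at $y$.

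\emph{Step 4: evaluation.} Put $d=d(y)$ if $y$ is degenerate, and $d=3$ otherwise. Take $R\asymp R_0|\tau|^{-1/d}$, with $R_0$ small and fixed. The domain of \eqref{eq-cut} is a union of balls of radius $\asymp R$, and $R|\tau|^{1/2}\to\infty$. A ball on which $\|dW\|\gg R$ contributes zero, as one sees by dividing it into balls of radius $\asymp|\tau|^{-1/2}$ on which the phase is linear. By Step 3, only a small neighborhood of $y$ remains.

There we use the coordinates \eqref{eq-split}. For fixed $v$, only the ball around $u'=0$ contributes. It gives $\gamma(\tau)|\tau|^{-r(y)/2}$ if $\|\theta(0,v)-\theta(y)\|\le R$, and is absent otherwise. By Step 3, this set of $v$ lies between two balls of radius $\asymp R$ around $0$. On it $\psi(\tau g(v))=1$, since $R_0$ is small. So \eqref{eq-cut} has absolute value $\asymp|\tau|^{-r(y)/2-c(y)/d}$. Comparing with $\delta(t)^{\sigma/2}\asymp|\tau|^{-\sigma H}$ proves the theorem.
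\end{proof}

\section{The proof of Theorem \ref{thm-main}}\label{sec-proof}

\emph{Part (1).} The $F$-points of the vector group $Y$ are Zariski dense. So there is $y\in Y(F)$ with $J(y)=\emptyset$, and Theorem \ref{thm-lower} gives $\sigma(G,K)\le L/(2H)$. The table in Proposition \ref{prop-table} shows that, for connected $I$,
\[
\frac{h_I+1}{3}\le\frac{H_I}{L_I}\le\frac{h_I+2}{3},\qquad \frac{b(I)}{L_I}\ll\frac{\log h_I}{h_I},\qquad \sigma_I\ge\frac{3}{4h_I}.
\]
In particular $L/(2H)\le3/(2(h+1))$. If $h_I\le h/2$, the last estimate gives $\sigma_I\ge3/(2h)$. If $h/2<h_I\le h$, the first two give $\sigma_I\ge3/(2h)-O(h^{-2}\log h)$. Theorem \ref{thm-upper} now gives the lower bound. This argument also proves the statement on reducible root systems made in the introduction.

\emph{Part (3).} Consider the subgroup of $Y$ fixed by the scaling with $\eps=-1$. It is a vector group defined over $F$, and consists of the polynomials in $z^2$. No $P_j$ vanishes identically on it. For $n-j$ even, this follows from $P_j(1+z^{n-j})\ne0$. For $j$ even, it then follows from $P_j(y)=\pm P_{n-j}(y^{-1})$. So the subgroup has an $F$-point $y$ with $J(y)=\emptyset$.

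Each $P_j$ has even weight $j(n-j)$. Hence $dP$ vanishes at $y$ on the directions $z,z^3,\dots,z^{n-2}$, and $c(y)\ge(n-1)/2$. As $d(y)\ge3$, Theorem \ref{thm-lower} gives
\[
\sigma(G,K)\le\frac1H\Big(\frac L2-\frac{n-1}{12}\Big)=\frac{3n-1}{2n(n+1)}.
\]

\emph{Part (2).} We have $\beta=0$ in type $A_1$, and $\beta\le1/3$ in rank two by Lemma \ref{lem-small}. So Theorem \ref{thm-upper} and parts (1) and (3) give the values $1/2$ and $1/3$ in the types $A_1$ and $A_2$.

Suppose the type is not $A_1$, $A_2$ or $A_3$. By Proposition \ref{prop-table}, $\sigma_I>1/h$ for every proper connected $I$. By Theorem \ref{thm-upper}, it suffices to show that $\beta(\Delta)<b^*(\Delta)$. When $b(\Delta)\le b^*(\Delta)$, this follows from \eqref{eq-strict} and $b^*(\Delta)>0$. The remaining cases are as follows.
\begin{itemize}
\item $B_2$ and $G_2$. Here $\beta\le1/3<b^*$.
\item $B_3$ and $C_3$. Here $\deg P=360/15=24$. If $J=J(y)\ne\emptyset$, then $c(y)\le1$ and $\beta(J)\le1/3$. If $J=\emptyset$, then $c(y)\le2$. In the case $c(y)=2$ we have $(d(y)-1)^2\le24$, so $d(y)\le5$. Hence $\beta\le8/5<5/3$.
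\item $D_4$. Here $\deg P=2160/45=48$. If $J$ has type $A_3$, then $b(J)\le1$, and $c(y)\le1$ by Lemma \ref{lem-corank}(3) and triality. For the other $J\ne\emptyset$, we have $c(y)\le2$ and $\beta(J)\le1/3$. If $J=\emptyset$, then $c(y)\le3$. In the case $c(y)=3$ we have $(d(y)-1)^3\le48$, so $d(y)\le4$. Hence $\beta\le5/2<8/3$.
\end{itemize}

Finally consider type $A_3$, where $L=6$ and $H=10$. Let $\sigma\le17/60$ and $\kappa=10\sigma$. We argue as in Theorem \ref{thm-upper}. If $J$ has no edges, $(J,|J|/2)$ is $d$-good for all $d$. If $J$ has type $A_2$, then $(J,4/3)$ is $\infty$-good. In the latter case, points $y\in\CC$ with $J(y)=J$ have $c(y)=0$ and $r(y)=3$, by Lemma \ref{lem-corank}(2).

So for $I=\Delta$ and $d=\infty$, every nondegenerate $y$ satisfies Proposition \ref{prop-ind}(a). A degenerate $y$ satisfies (b) provided that
\begin{equation}\label{eq-A3cond}
\kappa\le\frac52+\frac1{d(y)}.
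\end{equation}
By Lemma \ref{lem-small}, $d(y)\le4$. Hence $\Kl$ saves $11/40>1/4$. \qed

\section{The proof of Theorem \ref{thm-exact}}

In type $G_2$, Lemma \ref{lem-small} gives $\beta(\Delta)=1/3$ if $21$ is a square in $F$, and $\beta(\Delta)=0$ otherwise. By Theorem \ref{thm-upper}, $\Kl$ saves $17/96$ and $3/16$ respectively. These values are optimal by Theorem \ref{thm-lower}, applied in the first case to a degenerate $F$-point.

Now let $G$ have type $A_3$. Lemma \ref{lem-small} and Theorem \ref{thm-lower} give $\sigma(G,K)\le17/60$ for all $F$, and $\sigma(G,K)\le11/40$ if $-2$ is a square. We have already shown that $\Kl$ saves $11/40$. It remains to prove that it saves $17/60$ when $-2$ is not a square.

We run the proof of Proposition \ref{prop-ind} with $I=\Delta$, $\Phi=0$, $d=\infty$, $\sigma=17/60$ and $\kappa=17/6$. By Lemma \ref{lem-top}, this suffices. By \eqref{eq-A3cond} and Lemma \ref{lem-small}, the only $F$-points not yet covered are central translates of points $y=\exp(y_3z^3)$ with $d(y)=4$. For these, $J=\{\alpha_2\}$, $c(y)=1$ and $r(y)=4$. We prove \eqref{eq-term} near such a point directly.

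Case 2 gives a factor $|\tau'|^{-2}$ and a $4$-phase on $J$, with auxiliary variable $v$. Apply the shell decomposition again, now on $J$, with a new scale $\eps_1$. The critical points on the new shells are nondegenerate of rank one. Near each of them only one $\eps_1$ contributes, and
\[
|\eps_1|\asymp\delta_J(t')^{1/2}\asymp|P_2| .
\]
So we are left with finitely many terms of size
\begin{equation}\label{eq-last}
\ll|\tau'|^{-5/2}|\eps_1|^{1/2}\Big|\int\varphi(v)\psi(\tau'f(v))\,dv\Big| .
\end{equation}
Here $f$ is analytic in $v$ and in the remaining parameters, and $f^{(4)}\ne0$. If one of $f',f'',f'''$ is nonzero at the base point, the integral is $O(|\tau'|^{-1/3})$ by Lemma \ref{lem-vdc}, which is enough.

Otherwise, translate $v$ so that $f'''(0)=0$ for all values of the parameters. Then
\[
f'(v)=f_0+f_1v+v^3f_3(v),\qquad |f_3|\asymp1,
\]
and $R=\max(|f_0|^{1/3},|f_1|^{1/2})$ is small. We claim that $R\gg|P_2|^{1/2}$.

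Over $\ov F$, the function $f'$ has three zeros of absolute value $O(R)$, counted with multiplicity. Eliminating nondegenerate variables preserves the critical scheme. So these zeros give three points of one fibre of $P$, counted with multiplicity, which are near $y$ and at mutual distance $O(R)$. Near $y$, the last equation of \eqref{eq-A3} can be solved as
\[
y_1=\frac{y_2^2-P_2}{S}+O\big((y_2^2-P_2)^4\big).
\]
The fibre is then given by $E(y_2)=D$, where $E(y_2)=y_1y_2$. The function $E$ is odd, and
\[
|E''(y_2)|\asymp|y_2|,\qquad E'(y_2)=E'(0)+O(y_2^2),\qquad |E'(0)|\asymp|P_2| .
\]
At any of the three points, $|E''|\ll R$ and $|E'|\ll R^2$. Hence $|y_2|\ll R$ and $|P_2|\ll R^2$, as claimed.

Divide the $v$-integral into a disc of radius $R'\asymp R$ and the annuli $|v|=R'$ outside it. On each piece, rescale $v$ by an element of absolute value $R'$, and divide $f-f(0)$ by its fourth power. The resulting function has bounded coefficients. At each point of the piece, one of its first three derivatives is $\gg1$. By Lemma \ref{lem-vdc}, the piece contributes
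\[
\ll R'(|\tau'|R'^4)^{-1/3}=(|\tau'|R')^{-1/3}.
\]
The sum over the pieces is $\ll(|\tau'|R)^{-1/3}\ll|\tau'|^{-1/3}|\eps_1|^{-1/6}$. Therefore \eqref{eq-last} is $\ll|\tau'|^{-17/6}|\eps_1|^{1/3}$. Since $1/3>17/60$, this implies \eqref{eq-term}. \qed

\begin{thebibliography}{XXXXXX}

\bibitem[BK07]{BK07} A. Berenstein and D. Kazhdan, {\it Geometric and unipotent crystals II: from unipotent bicrystals to crystal bases}. Contemp. Math. 433 (2007), 13--88.

\bibitem[BM24]{BM24} V. Blomer and S. H. Man, {\it Bounds for Kloosterman sums on $\GL(n)$}. Math. Ann. 390 (2024), 1171--1200.

\bibitem[BT14]{BT14} F. Brumley and N. Templier, {\it Large values of cusp forms on $\GL(n)$}. arXiv:1411.4317.

\bibitem[BFG88]{BFG88} D. Bump, S. Friedberg and D. Goldfeld, {\it Poincar\'e series and Kloosterman sums for $\SL(3,\mathbb Z)$}. Acta Arith. 50 (1988), 31--89.

\bibitem[CCL26]{CCL26} L. Cai, J. Chai and Y. Liu, {\it Bessel distributions and Kloosterman sums}. arXiv:2606.29852.

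\bibitem[CCLY26]{CCLY26} L. Cai, J. Chai, Y. Liu and M. Yang, {\it Kloosterman sums and Pl\"ucker height zeta functions}. arXiv:2610.41332.

\bibitem[CLYY26]{CLYY26} L. Cai, H. Liu, M. Yang and W. Yang, {\it Stevens' approach to Kloosterman sums on split groups}. arXiv:2610.24399.

\bibitem[CK06]{CK06} L. Casian and Y. Kodama, {\it Singular structure of Toda lattices and cohomology of certain compact Lie groups}. arXiv:math/0602229.

\bibitem[Clu11]{Clu11} R. Cluckers, {\it Analytic van der Corput lemma for $p$-adic and $\mathbb F_q((t))$ oscillatory integrals, singular Fourier transforms, and restriction theorems}. Expo. Math. 29 (2011), 371--386.

\bibitem[DF97]{DF97} R. D\k{a}browski and B. Fisher, {\it A stationary phase formula for exponential sums over $\mathbb Z/p^m\mathbb Z$ and applications to $\GL(3)$-Kloosterman sums}. Acta Arith. 80 (1997), 1--48.

\bibitem[DR98]{DR98} R. D\k{a}browski and M. Reeder, {\it Kloosterman sets in reductive groups}. J. Number Theory 73 (1998), 228--255.

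\bibitem[GSW21]{GSW21} D. Goldfeld, E. Stade and M. Woodbury, {\it An orthogonality relation for $\GL(4,\mathbb R)$} (with an appendix by B. Huang). Forum Math. Sigma 9 (2021).

\bibitem[Hei85]{Hei85} D. B. Heifetz, {\it $p$-adic oscillatory integrals and wave front sets}. Pacific J. Math. 116 (1985), 285--305.

\bibitem[JY99]{JY99} H. Jacquet and Y. Ye, {\it Germs of Kloosterman integrals for $\GL(3)$}. Trans. Amer. Math. Soc. 351 (1999), 1227--1255.

\bibitem[Kos59]{Kos59} B. Kostant, {\it The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}. Amer. J. Math. 81 (1959), 973--1032.

\bibitem[Kos78]{Kos78} B. Kostant, {\it On Whittaker vectors and representation theory}. Invent. Math. 48 (1978), 101--184.

\bibitem[Lin26]{Lin26} J. Linn, {\it Bounds for Kloosterman sums for $\GL_n$}. Adv. Math. 499 (2026); arXiv:2412.04976.

\bibitem[Man22]{Man22} S. H. Man, {\it Symplectic Kloosterman sums and Poincar\'e series}. Ramanujan J. 57 (2022), 707--753.

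\bibitem[Mia24]{Mia24} X. Miao, {\it Bessel functions and Kloosterman integrals on $\GL(n)$}. J. Funct. Anal. 286 (2024), 110267.

\bibitem[Rie08]{Rie08} K. Rietsch, {\it A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$}. Adv. Math. 217 (2008), 2401--2442.

\bibitem[Sal32]{Sal32} H. Sali\'e, {\it \"Uber die Kloostermanschen Summen $S(u,v;q)$}. Math. Z. 34 (1932), 91--109.

\bibitem[Spr98]{Spr98} T. A. Springer, {\it Linear algebraic groups}, 2nd ed. Progress in Mathematics 9, Birkh\"auser, 1998.

\bibitem[Ste87]{Ste87} G. Stevens, {\it Poincar\'e series on $\GL(r)$ and Kloostermann sums}. Math. Ann. 277 (1987), 25--51.

\bibitem[Wei48]{Wei48} A. Weil, {\it On some exponential sums}. Proc. Natl. Acad. Sci. USA 34 (1948), 204--207.

\end{thebibliography}
\end{document}
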